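\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbf T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Regularity of soap films at tetrahedral junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove real analyticity, in every dimension, of the set along which six sheets of a soap film or of a minimizing bubble cluster meet in the tetrahedral pattern. This set was known to be of class $C^{1,\alpha}$. We also determine the regularity of the sheets and triple junctions which end there. They are of class $C^{1,\alpha_*}$, where $\alpha_*=\pi/\arccos(-1/3)-1=0.644\ldots$, and an explicit area minimizing film shows that this exponent is optimal. In particular, the curvature of a singular curve of a minimizing film in $\R^3$ can be unbounded at a tetrahedral point.
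\end{abstract}

\section{Introduction}

According to Plateau's laws, a soap film has two kinds of interior singularities. Three sheets may meet along a curve at $120^\circ$, and four such curves may meet at a point, as in the cone over the edges of a regular tetrahedron. These laws continue to be studied; see for instance \cite{CL} on the classification of minimizing sets and \cite{DG} on the behaviour at a boundary. This paper is about the exact regularity of a film at singularities of the second kind, in any dimension.

Almgren \cite{Alm} established the existence and almost everywhere regularity of minimizing clusters. Taylor \cite{Tay} proved that a two-dimensional film in $\R^3$ is locally a $C^{1,\alpha}$ image of a plane or of one of the two singular cones; see also David \cite{Dav}. For $n$-dimensional clusters in $\R^{n+1}$, the analogous description outside a set of dimension $n-3$ was announced by White \cite{Wh} and proved by Colombo, Edelen and Spolaor \cite{CES}, who built on the work of Simon \cite{Sim}. Here the triple junctions have dimension $n-1$, and the tetrahedral points form a manifold of dimension $n-2$.

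Higher regularity at triple junctions is classical. Nitsche \cite{Nit} showed that the singular curves are smooth, and Kinderlehrer, Nirenberg and Spruck \cite{KNS} showed by a hodograph transformation that triple junctions are analytic; see also Krummel \cite{Kr}. This method reduces the problem to an elliptic system in a half-space. It does not apply at a tetrahedral point, where every sheet has a corner. There, to our knowledge, the best result has remained $C^{1,\alpha}$ regularity with an unspecified $\alpha>0$, both for the sheets and for the manifold of tetrahedral points. In their solution of the Gaussian multi-bubble conjecture, Milman and Neeman \cite{MN} therefore had to allow for unbounded curvature near these points. They proved that it is square integrable on the sheets and integrable on the triple junctions.

We show that the manifold of tetrahedral points is real analytic, like the other two strata. The main idea is taken from the work of Chen, Li and Wang \cite{CLW} on water waves with H\"older continuous vorticity, which followed Constantin and Escher \cite{CE}. They fix the domain, differentiate only in the direction in which the problem is translation invariant, and bound the successive derivatives with one Schauder estimate. The rough vorticity is never differentiated. In our problem the rough object is the tetrahedral cone in the cross-section. To use their idea we construct a parametrization which is preserved by reparametrizations along the junction, and we prove a Schauder estimate on the cone. We localize the induction with the parameter device of Angenent \cite{Ang} and Escher, Pr\"uss and Simonett \cite{EPS}. For analyticity of a free boundary of codimension two in a different problem, see \cite{KPS}.

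We then determine the regularity across the junction. The sheets and triple junctions are $C^{1,\alpha_*}$ with $\alpha_*=0.644\ldots$, and their curvature is bounded by the distance to the junction raised to the power $\alpha_*-1$. We give an area minimizing film for which this rate is attained. Its curved sheets are minimal surfaces meeting two planes at constant angles, a class for which Brakke \cite{Br} found Weierstrass representations. We prove minimality by a paired calibration in the sense of Lawlor and Morgan \cite{LM}.

The proofs use only the equilibrium equations and the known $C^{1,\alpha}$ description, so they cover films and clusters alike. We work in Euclidean space with equal surface tensions, and we do not study the remaining singular set of dimension $n-3$.

The plan is as follows. Section \ref{s2} contains the main results, the reduction to a fixed cone and the basic linear estimates. Analyticity is proved in Section \ref{s3}, and the $C^{1,\alpha_*}$ estimate in Section \ref{s4}. The example is constructed in Section \ref{s5}.

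\section{Preliminaries and main results}\label{s2}

\subsection{The governing equations for tetrahedral junctions}

Let $n\ge2$ and $m=n-2$. We write points of $\R^{n+1}$ as $X=(x,y)\in\R^3\times\R^m$ and identify $\R^3$ with $\R^3\times\{0\}$. Fix unit vectors $b_1,\dots,b_4\in\R^3$ with $b_i\cdot b_j=-1/3$ for $i\ne j$. Then $\sum b_l=0$ and $\sum b_l\otimes b_l=\frac43I$. Put
\[
\omega=\arccos(-1/3),\qquad \alpha_*=\frac\pi\omega-1=0.6442\ldots
\]
The letters $i,j,k,l$ always denote a permutation of $1,2,3,4$. The model cone $\T$ is the union of the six \emph{faces} $S_{ij}=S_{ji}$. Its faces, \emph{edges} and \emph{spine} are
\[
S_{ij}=\{sb_k+tb_l:s,t\ge0\}\times\R^m,\quad
\Gamma_l=\{tb_l:t\ge0\}\times\R^m,\quad \Gamma_0=\{0\}\times\R^m .
\]
The vector $\nu_{ij}=(b_j-b_i)/|b_j-b_i|$ is normal to $S_{ij}$. The faces $S_{ij},S_{jk},S_{ki}$ meet along $\Gamma_l$, and $\nu_{ij}+\nu_{jk}+\nu_{ki}=0$.

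\begin{definition}\label{def}
A point $P$ of a set $M\subset\R^{n+1}$ is a \emph{tetrahedral point} if, for some $\alpha\in(0,1)$, there is a $C^{1,\alpha}$ diffeomorphism $\Psi$ from a neighbourhood of $0$ onto a neighbourhood of $P$, which takes $0$ to $P$ and $\T$ to $M$, and for which the following holds. Let $M_{ij},M_l,M_0$ be the images of $S_{ij},\Gamma_l,\Gamma_0$, and let $N_{ij}$ be the unit normal of $M_{ij}$ in the direction of $(D\Psi)^{-T}\nu_{ij}$. Then the interior of $M_{ij}$ is smooth, and for some constants $H_{ij}$,
\begin{subequations}\label{geo}
\begin{align}
\Delta_{M_{ij}}X&=H_{ij}N_{ij}&&\text{in the interior of }M_{ij},\label{geo1}\\
N_{ij}+N_{jk}+N_{ki}&=0&&\text{on }M_l .\label{geo2}
\end{align}
\end{subequations}
We call the $M_{ij}$ \emph{sheets}, the $M_l$ \emph{triple junctions} and $M_0$ the \emph{tetrahedral stratum}.
\end{definition}

Thus the sheets have constant mean curvature and meet at $120^\circ$. After decreasing $\alpha$, we assume from now on that $\alpha<\alpha_*$.

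We recall the known structure theorem \cite{Tay,CES}, which is stated in this form in \cite{MN}. Let $M$ be the boundary of a perimeter minimizing cluster in $\R^{n+1}$. Outside a closed set of Hausdorff dimension at most $n-3$, every point of $M$ is a regular point, or a point where three sheets meet at $120^\circ$, or a tetrahedral point. The last case occurs when the tangent cone is congruent to $\T$. For $n=2$ the exceptional set is empty, and the statement also holds for Almgren minimal sets and for locally area minimizing partitions. At points of the first two kinds, the sheets and their common boundary are analytic \cite{KNS}.

\subsection{Statement of the main results}

\begin{theorem}\label{th1}
Let $P$ be a tetrahedral point of $M\subset\R^{n+1}$, $n\ge3$. Near $P$, the tetrahedral stratum $M_0$ is a real analytic submanifold of dimension $n-2$. The restrictions of the normals $N_{ij}$ to $M_0$ are real analytic, so the tangent cone of $M$ varies analytically along $M_0$.
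\end{theorem}

With the structure theorem this gives the following.

\begin{corollary}
Outside a closed set of dimension at most $n-3$, the boundary of a perimeter minimizing cluster in $\R^{n+1}$ is a disjoint union of real analytic submanifolds of dimensions $n$, $n-1$ and $n-2$. They consist of the regular, triple and tetrahedral points, respectively.
\end{corollary}

The next two theorems describe the film in the transverse directions. They include the classical case $n=2$, where $M_0=\{P\}$.

\begin{theorem}\label{th2}
Let $P$ be a tetrahedral point of $M\subset\R^{n+1}$, $n\ge2$. Near $P$, the second fundamental forms of the sheets and of the triple junctions satisfy
\begin{equation}\label{curv}
|\mathrm{II}(X)|\le C\dist(X,M_0)^{\alpha_*-1}.
\end{equation}
The sheets and triple junctions are $C^{1,\alpha_*}$ up to $M_0$, that is, their tangent spaces are H\"older continuous with exponent $\alpha_*$.
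\end{theorem}

\begin{theorem}\label{th3}
For each $n\ge2$ there is a partition of a ball in $\R^{n+1}$ into four sets with the following properties. It minimizes the total area of the interfaces under compactly supported changes, and the centre is a tetrahedral point. On four of the sheets and on all the triple junctions, $|\mathrm{II}|$ is comparable to $\dist(\cdot,M_0)^{\alpha_*-1}$. These sheets and junctions are not $C^{1,\beta}$ up to $M_0$ for any $\beta>\alpha_*$.
\end{theorem}

\begin{remark}
By \eqref{curv}, near a tetrahedral point the curvature is in $L^q$ on the sheets for $q<2/(1-\alpha_*)=5.62\ldots$, and on the triple junctions for $q<1/(1-\alpha_*)=2.81\ldots$. By Theorem \ref{th3} both ranges are sharp. The exponents obtained in \cite{MN} were $2$ and $1$.
\end{remark}

\subsection{Reformulation}

For $x=sb_k+tb_l$ put $r=s+t$ and $\vartheta=s/r$. The function $r$ is continuous on $\T$ and linear on each face, and $|x|\le r\le\sqrt3|x|$. Let
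\[
Q_\rho=\{X\in\T:r\le\rho,\ |y|\le\rho\}.
\]
Function spaces on $\T$ are understood face by face, up to the boundary of each face.

We shall parametrize $M$ by $X\mapsto X+w(X)$, where $w:\T\to\R^3$ is continuous. Only the normal components $u_{ij}=w\cdot\nu_{ij}$ satisfy an elliptic equation, so the other components must be expressed through them. For triple junctions this is a familiar device; see \cite{DGK}. Here we need a version which works at the spine and does not mix different values of $(r,y)$. Set
\[
w_l(r,y)=w(rb_l,y),\qquad \bar w=\tfrac14\sum_lw_l,\qquad
Ew=\vartheta\, w_k(r,y)+(1-\vartheta)\,w_l(r,y)\ \text{ on }S_{ij}.
\]
Let $\pi_{ij}$ be the orthogonal projection onto the hyperplane $\nu_{ij}^\perp$. We call $w$ \emph{adapted} if
\begin{equation}\label{gauge}
b_l\cdot(w_l-\bar w)=0\ \text{ for all }l,\qquad \pi_{ij}w=\pi_{ij}Ew\ \text{ on }S_{ij}.
\end{equation}
These linear conditions are preserved by multiplication by a function of $(r,y)$, and by composition with a map which changes only $(r,y)$. In particular they are preserved by the dilations $w^\rho(X)=w(\rho X)/\rho$.

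\begin{lemma}\label{ext}
If $w_1,\dots,w_4$ agree at $r=0$, then $\|Ew\|_{C^{1,\alpha}}\le C\sum_l\|w_l\|_{C^{1,\alpha}}$. If $w$ is adapted, then
\begin{equation}\label{wu}
\|w\|_{C^{1,\alpha}}\le C\sum\|u_{ij}\|_{C^{1,\alpha}}.
\end{equation}
Both estimates hold on $\T$ and on $Q_1$.
\end{lemma}

\begin{proof}
Write $Ew=w_l+\vartheta h$, where $h=w_k-w_l$ vanishes at $r=0$. Then
\[
\p_y(\vartheta h)=\vartheta\,\p_yh,\qquad
\nabla_x(\vartheta h)=\frac hr\nabla s+\vartheta\Big(\p_rh-\frac hr\Big)\nabla r .
\]
The function $h/r=\int_0^1\p_rh(\tau r,y)\,d\tau$ is $C^\alpha$. The functions $\p_yh$ and $\p_rh-h/r$ are $C^\alpha$ and vanish at $r=0$. Multiplication by $\vartheta$ is bounded on such functions, because $0\le\vartheta\le1$ and $|\nabla\vartheta|\le C/r$. This proves the first estimate.

The component of $w_l$ orthogonal to $b_l$ is $w_l^\perp=\frac23(u_{ij}\nu_{ij}+u_{jk}\nu_{jk}+u_{ki}\nu_{ki})$, evaluated on $\Gamma_l$. If $w$ is adapted, then $w_l=w_l^\perp+(b_l\cdot\bar w)b_l$. Averaging over $l$ gives $\bar w=\frac38\sum w_l^\perp$. Hence the $w_l$ are controlled by the $u_{ij}$, and so is $w=\pi_{ij}Ew+u_{ij}\nu_{ij}$.
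\end{proof}

Let $p$ be a small linear map from $\nu_{ij}^\perp$ to $\R^3$. Let $N_{ij}(p)$ be the unit normal near $\nu_{ij}$ to the image of $I+p$. With $G=(I+p)^T(I+p)$, put
\[
a_{ij}(p)=\sqrt{\det G}\;G^{-1}p^T\nu_{ij},\qquad c_{ij}(p)=\sqrt{\det G}\;N_{ij}(p)\cdot\nu_{ij}.
\]
These functions are analytic, and
\begin{equation}\label{lin}
a_{ij}(p)=p^T\nu_{ij}+O(|p|^2),\qquad N_{ij}(p)=\nu_{ij}-p^T\nu_{ij}+O(|p|^2).
\end{equation}
Note that $(Dw)^T\nu_{ij}=\nabla u_{ij}$. For the parametrization $X+w(X)$, the $\nu_{ij}$-component of \eqref{geo1} and the condition \eqref{geo2} become
\begin{subequations}\label{sys}
\begin{align}
\dv a_{ij}(Dw)&=H_{ij}\,c_{ij}(Dw)&&\text{weakly in the interior of }S_{ij},\label{sys1}\\
N_{ij}(Dw)+N_{jk}(Dw)+N_{ki}(Dw)&=0&&\text{on }\Gamma_l.\label{sys2}
\end{align}
\end{subequations}

\begin{proposition}\label{param}
Let $P$ be a tetrahedral point and $\eps>0$. There is $\rho_0>0$ such that the following holds for every $Z\in M_0$ close to $P$. After a rigid motion taking $Z$ to $0$ and a dilation by $1/\rho_0$, there is an adapted field $w$ with
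\[
\|w\|_{C^{1,\alpha}(\T)}+\max|H_{ij}|\le\eps,\qquad w(0)=0,\qquad Dw(0)=0,
\]
such that $X\mapsto X+w(X)$ parametrizes $M$ on $Q_5$. It takes faces to sheets, edges to triple junctions and the spine to $M_0$, and its image contains $M\cap\{|X|<1\}$. In particular \eqref{sys} holds in $Q_5$.
\end{proposition}

\begin{proof}
All four relations \eqref{geo2} hold at $Z$. So the $N_{ij}(Z)$ are the edge vectors of a regular tetrahedron, and $N_{ij}(Z)=O\nu_{ij}$ for an orthogonal matrix $O$. Since
\[
S_{ij}=\{X:\nu_{ij}\cdot X=0,\ \nu_{ik}\cdot X\ge0,\ \nu_{il}\cdot X\ge0\},
\]
the differential of $\Psi$ at $\Psi^{-1}(Z)$ maps $S_{ij}$ onto $OS_{ij}$. After a rigid motion of the target and an affine change of the source which preserves every face, we may therefore assume that $Z=\Psi(0)=0$ and $D\Psi(0)=I$.

Now dilate, and cut off $\Psi-\mathrm{id}$ outside $\{|X|\le20\}$. This makes the $H_{ij}$ and the global $C^{1,\alpha}$ norm of $\Psi-\mathrm{id}$ as small as we like, uniformly in $Z$. Let $\Psi''$ be the $\R^m$-component of $\Psi$. The diffeomorphism $(x,y)\mapsto(x,\Psi''(x,y))$ preserves each face. Composing $\Psi$ with its inverse, we obtain
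\[
\Psi(x,y)=(x+\psi(x,y),y),\qquad \|\psi\|_{C^{1,\alpha}}\le\eps',\qquad \psi=O(|X|^{1+\alpha}),
\]
with $\eps'$ as small as we like.

We first define $w$ on the edges, by
\[
w_l(r,y)=(t_l-r)b_l+\psi(t_lb_l,y),
\]
so that $(rb_l+w_l,y)=\Psi(t_lb_l,y)$. The first condition in \eqref{gauge} is then the system
\[
(t_l-r)-\frac14\sum_{q=1}^4(b_l\cdot b_q)(t_q-r)
=-b_l\cdot\Big(\psi(t_lb_l,y)-\frac14\sum_{q=1}^4\psi(t_qb_q,y)\Big)
\]
for $t_1,\dots,t_4$. The matrix on the left has eigenvalues $1$ and $2/3$. The right side has $C^{1,\alpha}$ norm at most $C\eps'$ and vanishes when all $t_q$ are zero. By the contraction principle and the implicit function theorem there is a unique solution, with $\|t_l-r\|_{C^{1,\alpha}}\le C\eps'$ and $t_l(0,y)=0$. So the $w_l$ agree at $r=0$.

Next, $\Psi(\nu_{ij}^\perp)$ is the graph over $\nu_{ij}^\perp$ of a function $\zeta_{ij}$ with $\|\zeta_{ij}\|_{C^{1,\alpha}}\le C\eps'$. On $S_{ij}$ define
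\begin{equation}\label{wdef}
w=\pi_{ij}Ew+\zeta_{ij}(X+\pi_{ij}Ew)\,\nu_{ij}.
\end{equation}
This agrees with $w_k$ and $w_l$ on the edges, and it is adapted. By Lemma \ref{ext}, $\|w\|_{C^{1,\alpha}}\le C\eps'$. The construction also gives $w=O(|X|^{1+\alpha})$.

It remains to see that $X+w(X)$ maps $S_{ij}$ bijectively onto $\Psi(S_{ij})$. For fixed $y$, write $\Xi=\Psi^{-1}(X+w(X))$ in the coordinates $(s,t)$. It is a map of the closed quadrant into $\R^2$ with
\begin{equation}\label{quad}
|D\Xi-I|\le\tfrac14,\qquad \Xi_1(0,t)=0,\qquad \Xi_2(s,0)=0 .
\end{equation}
Such a map is injective and satisfies $|\Xi_1-s|\le s/4$ and $|\Xi_2-t|\le t/4$. So it maps the quadrant into itself, and the interior into the interior. It is onto, because $(s,t)\mapsto(s_0,t_0)+(s,t)-\Xi(s,t)$ is a contraction of the box $[0,2s_0]\times[0,2t_0]$.
\end{proof}

\subsection{Notation and some useful inequalities}

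Constants $C$ depend only on $n$ and the H\"older exponents unless otherwise stated. For $Z\in\Gamma_0$ let $B_\rho(Z)=\{X\in\T:|X-Z|<\rho\}$, and put
\[
\|u\|_{Z,\rho}=\Big(\rho^{-n}\int_{B_\rho(Z)}u^2\Big)^{1/2}.
\]
We omit $Z$ when $Z=0$. Integrals over $\T$ are sums over the six faces.

A family $u=(u_{ij})$ of functions on the faces, with $u_{ji}=-u_{ij}$, is \emph{compatible} if $u_{ij}+u_{jk}+u_{ki}=0$ on each $\Gamma_l$. The normal components of a continuous field are compatible. In view of \eqref{lin}, the linear problem to be studied is
\begin{equation}\label{LP}
\Delta u_{ij}=\dv F_{ij}+f_{ij}\ \text{ inside }S_{ij},\qquad
\nabla u_{ij}+\nabla u_{jk}+\nabla u_{ki}=g\ \text{ on }\Gamma_l .
\end{equation}
Here $u$ is a compatible $C^1$ family, $F$ and $g$ are continuous, and $f$ is bounded.

Along $\Gamma_l$, let $\tau_{ij}$ be the outer conormal of $S_{ij}$ and $d_{ij}=\nabla u_{ij}\cdot\tau_{ij}$. The three conormals meet at $120^\circ$, so
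\begin{equation}\label{conormal}
g\cdot\tau_{ij}=\tfrac32d_{ij}-\tfrac12(d_{ij}+d_{jk}+d_{ki}).
\end{equation}
Let $\varphi\in H^1$ be compatible and vanish outside $B_\rho(Z)$. The field $\nabla u-F$ is continuous with bounded divergence. The divergence theorem and \eqref{conormal} give
\[
\int\nabla u\cdot\nabla\varphi=\int(F\cdot\nabla\varphi-f\varphi)
+\sum_l\int_{\Gamma_l}\sum_{\rm cyclic}\big(\tfrac23g-F_{ij}\big)\cdot\tau_{ij}\,\varphi_{ij}.
\]
By the trace and Poincar\'e inequalities on each face,
\begin{equation}\label{energy}
\Big|\int\nabla u\cdot\nabla\varphi\Big|\le C\rho^{n/2}\sup_{B_\rho(Z)}\big(|F|+|g|+\rho|f|\big)\,\|\nabla\varphi\|_{L^2}.
\end{equation}

Near a point of $\Gamma_l\setminus\Gamma_0$, identify the three faces with one half-space. The sum of the three functions then solves a Dirichlet problem. By \eqref{conormal}, their differences solve Neumann problems. Apply the standard interior and boundary $C^{1,\alpha}$ estimates for equations in divergence form \cite{GT,Lie}. For $u\in C^{1,\alpha}$ and $A=A_\rho(Z)=B_\rho(Z)\cap\{|x|\ge\rho/8\}$ they give
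\begin{equation}\label{away}
\sup_A|\nabla u|+\rho^\alpha[\nabla u]_{\alpha;A}\le C\Big(\rho^{-1}\|u\|_{Z,2\rho}+\sup\big(|F|+|g|+\rho|f|\big)+\rho^\alpha\big([F]_\alpha+[g]_\alpha\big)\Big),
\end{equation}
where the norms on the right are taken over $B_{2\rho}(Z)$. We shall also use the interpolation inequality
\begin{equation}\label{interp}
\|u\|_{C^1}\le\theta\|u\|_{C^{1,\alpha}}+C_\theta\|u\|_{L^2},\qquad\theta>0,
\end{equation}
on each fixed set $Q_\rho$.

The behaviour at the spine is governed by the homogeneous solutions. Call a compatible family $h\in H^1_{\rm loc}$ \emph{harmonic} if $\int\nabla h\cdot\nabla\varphi=0$ for all compatible $\varphi\in H^1$ with compact support. The computation below is the usual one for a network with equal edge lengths; compare \cite{vB,CES}.

\begin{lemma}\label{spec}
There are homogeneous harmonic families $h_1,h_2,\dots$ of degrees $0\le d_1\le d_2\le\dots\to\infty$, orthogonal in every $L^2(B_\rho)$, such that every harmonic $h\in H^1(B_\rho)$ is a sum $\sum c_qh_q$. All degrees below $2$ belong to $\{0,1,1+\alpha_*\}$.
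\end{lemma}

\begin{proof}
The link $\T\cap\{|X|=1\}$ consists of six Lipschitz domains. Hence the Dirichlet form on its compatible $H^1$ families has an orthonormal basis of eigenfunctions $\phi_q$. Write the eigenvalues as $d_q(d_q+n-2)$ with $d_q\ge0$, and put $h_q=|X|^{d_q}\phi_q$. These families are harmonic, since a point has zero capacity. If $h$ is harmonic, its coefficient along $\phi_q$ solves an Euler equation in $|X|$. The singular solution of this equation has infinite energy, so the expansion follows.

Let $n=2$, and let $\phi$ be an eigenfunction with eigenvalue $d^2>0$. For an even permutation $(i,j,k,l)$, let $\phi^{kl}(\theta)$ be $\phi_{ij}$ as a function of the arclength $\theta\in[0,\omega]$ from $b_k$ to $b_l$. Then $\phi^{lk}(\theta)=-\phi^{kl}(\omega-\theta)$. Compatibility and the natural boundary condition at $b_k$ read
\[
\sum_{l\ne k}\phi^{kl}(0)=0,\qquad (\phi^{kl})'(0)=p_k\ \text{ independently of }l .
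\]
It follows that $(\phi^{kl})'(\omega)=p_l$. Solving $\phi''=-d^2\phi$, we get
\[
p_l=p_k\cos d\omega-d\,\phi^{kl}(0)\sin d\omega,
\qquad\text{and so}\qquad \sum_{l\ne k}p_l=3p_k\cos d\omega .
\]
If $(p_1,\dots,p_4)\neq0$, then $3\cos d\omega$ is an eigenvalue of the adjacency matrix of the complete graph on four vertices. So $\cos d\omega\in\{1,-1/3\}$, which forces $d=1$ or $d\ge2\pi/\omega-1>2$. If all $p_k$ vanish, then some $\phi^{kl}(0)$ is nonzero, so $\sin d\omega=0$. This forces $d=\pi/\omega=1+\alpha_*$ or $d>3$.

Let $n>2$, and let $h\ne0$ be harmonic and homogeneous of degree $d$. Its difference quotients in $y$ are harmonic. By Caccioppoli's inequality, $\p_yh$ is therefore a harmonic family in $H^1_{\rm loc}$, homogeneous of degree $d-1$. If $0<d<1$, the expansion shows that $\p_yh=0$, and this contradicts the case $n=2$. So there are no degrees in $(0,1)$. If $1<d<2$, it follows again that $\p_yh=0$, and the case $n=2$ gives $d=1+\alpha_*$.
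\end{proof}

\begin{lemma}\label{decay}
Let $\beta\in(0,1)$, $\beta\ne\alpha_*$. Let $u$ solve \eqref{LP} in $B_1$, with $u(0)=0$, $\nabla u(0)=0$, $|F|+|g|\le K|X|^\beta$ and $|f|\le K$. Then
\[
\|u\|_\rho\le C(K+\|u\|_1)\,\rho^{1+\min\{\beta,\alpha_*\}},\qquad0<\rho\le1 .
\]
\end{lemma}

\begin{proof}
We use Campanato's iteration. Let $\mathcal P$ be the span of the $h_q$ with $d_q<1+\beta$. By Lemma \ref{spec}, the smallest remaining degree $d$ satisfies $d>1+\beta$. Let $P_\rho$ be the $L^2(B_\rho)$ projection of $u$ onto $\mathcal P$, and let $e(\rho)=\|u-P_\rho\|_\rho$.

Let $h$ be the harmonic family in $B_\rho$ with the same values as $u$ on $\{|X|=\rho\}$. Taking $\varphi=u-h$ in \eqref{energy} gives $\|u-h\|_\rho\le CK\rho^{1+\beta}$. The part $h'$ of $h$ orthogonal to $\mathcal P$ satisfies
\[
\|h'\|_{\rho/2}\le2^{-d}\|h'\|_\rho\le2^{-d}\|h-P_\rho\|_\rho .
\]
Hence $e(\rho/2)\le2^{-d}e(\rho)+CK\rho^{1+\beta}$. With $K'=K+\|u\|_1$, iteration gives $e(\rho)\le CK'\rho^{1+\beta}$.

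The coefficients of $h_q$ in $P_\rho$ and in $P_{\rho/2}$ therefore differ by at most $CK'\rho^{1+\beta-d_q}$. Summing over dyadic scales, we find $P_0\in\mathcal P$ with $\|P_0\|_1\le CK'$ and $\|u-P_0\|_\rho\le CK'\rho^{1+\beta}$. Since $u=o(|X|)$, $P_0$ has no components of degree $0$ or $1$. So $P_0=0$ if $\beta<\alpha_*$, and $P_0$ is homogeneous of degree $1+\alpha_*$ if $\beta>\alpha_*$.
\end{proof}

\section{Analyticity of the tetrahedral stratum}\label{s3}

From now on, $\eps$ in Proposition \ref{param} is a small constant depending only on $n$ and $\alpha$. Theorem \ref{th1} will follow from the first estimate below. The second is needed in Section \ref{s4}.

\begin{proposition}\label{main}
Let $w$ be the field of Proposition \ref{param}, or one of its dilations $w^\rho$ with $0<\rho\le1$. Let $H_{ij}$ be the corresponding mean curvatures, and put $\delta=\|w\|_{C^{1,\alpha}(Q_4)}+\max|H_{ij}|$. Then there is a constant $L$ such that
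\begin{equation}\label{fact}
\|\p_y^\gamma w\|_{C^{1,\alpha}(Q_1)}\le L^{|\gamma|+1}|\gamma|!\qquad\text{for all }\gamma\in\mathbb N^m .
\end{equation}
Moreover, on each face and on each edge,
\begin{equation}\label{second}
|D^2w|\le C\delta\qquad\text{in }Q_1\cap\{r\ge1/4\}.
\end{equation}
\end{proposition}

\begin{remark}
We have $\delta\le C\eps$ for all these dilations, because $w(0)=0$ and dilation multiplies $H_{ij}$ by $\rho$.
\end{remark}

To deduce Theorem \ref{th1}, observe that near $P$ the stratum $M_0$ is the graph of $y\mapsto w(0,y)$. Along it the normals are $N_{ij}(Dw(0,y))$. By \eqref{fact}, both $w(0,y)$ and $Dw(0,y)$ are analytic in $y$.

The proof of the proposition rests on two lemmas, which are proved at the end of the section. The first is the Schauder estimate on the cone.

\begin{lemma}\label{schauder}
Let $u\in C^{1,\alpha}(\T)$ be compatible, vanish outside $Q_4$ and solve \eqref{LP} on $\T$. Then
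\[
\|u\|_{C^{1,\alpha}}\le C\big(\|F\|_{C^\alpha}+\|f\|_{L^\infty}+\|g\|_{C^\alpha}\big).
\]
\end{lemma}

The second is an abstract form of the induction on the number of derivatives. As in \cite{CLW}, an a priori estimate suffices, and the linear operator need not be onto.

\begin{lemma}\label{induct}
Let $\cX,\cY$ be Banach spaces, and let $\mathcal G$ be a real analytic map from a neighbourhood of $(0,0)\in\R^{m+1}\times\cX$ into $\cY$. Assume that $\mathcal G(0,0)=0$ and that $\cL_0=D_v\mathcal G(0,0)$ satisfies $\|v\|\le C_0\|\cL_0v\|$. Suppose that for all small $\lambda$ we are given $v_\lambda\in\cX$ with $\mathcal G(\lambda,v_\lambda)=0$ and $\|v_\lambda\|=O(|\lambda|)$. Then $\lambda\mapsto v_\lambda$ is analytic near $0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{main}]
\emph{Step 1) The spaces.} Let $\cX$ be the Banach space of adapted fields in $C^{1,\alpha}(\T)$ which vanish outside $Q_4$. Consider the triples $(F,f,g)\in C^\alpha\times L^\infty\times C^\alpha$ as in \eqref{LP}. Let $\cY$ be their quotient by the closed subspace on which $g=0$ and $\dv F+f=0$ inside the faces. For $v\in\cX$ with normal components $u$, let $\cL v$ be the class of the triple
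\[
(\nabla u,\ 0,\ \nabla u_{ij}+\nabla u_{jk}+\nabla u_{ki}).
\]
Apply Lemma \ref{schauder} to an arbitrary representative of this class. Together with \eqref{wu}, this gives
\begin{equation}\label{below}
\|v\|_\cX\le C_1\|\cL v\|_\cY .
\end{equation}

\emph{Step 2) A family of equations.} Fix smooth functions $\chi,\eta_0,\eta_1$ of $(r,y)$ as follows. The function $\chi$ equals $1$ on $Q_3$ and vanishes outside $Q_4$. The function $\eta_1$ equals $1$ on $Q_1$ and vanishes outside $Q_2$. The function $\eta_0$ equals $1$ on $Q_1\cap\{r\ge1/4\}$ and vanishes outside $Q_2\cap\{r\ge1/8\}$. For small $\lambda=(\lambda_0,\lambda')\in\R\times\R^m$ define
\[
\Phi_\lambda:(r,\vartheta,y)\mapsto(r+\lambda_0\eta_0,\ \vartheta,\ y+\eta_1\lambda').
\]
This is a smooth diffeomorphism of each closed face, affine in $\lambda$ in Cartesian coordinates. It preserves the edges and is the identity outside $Q_2$. Since it changes only $(r,y)$, the fields
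\[
w_\lambda=(\chi w)\circ\Phi_\lambda
\]
belong to $\cX$, and $\|w_\lambda\|_\cX\le C\delta$.

For small $v\in\cX$ put $J=\det D\Phi_\lambda$ and $p=Dv\,(D\Phi_\lambda)^{-1}$ on each face. Let $\cN(\lambda,v)\in\cY$ be the class of
\[
\Big(J(D\Phi_\lambda)^{-1}a_{ij}(p),\ \ -H_{ij}Jc_{ij}(p),\ \ -N_{ij}(p)-N_{jk}(p)-N_{ki}(p)\Big).
\]
As $C^\alpha$ is a Banach algebra, $\cN$ is analytic in $(\lambda,v)$ and in the parameters $H=(H_{ij})$ near the origin. When $H=0$, we have $\cN(\lambda,0)=0$ for all $\lambda$, and $D_v\cN(0,0)=\cL$ by \eqref{lin}.

The class $\cN(0,w_0)$ is determined by a distribution $\mathcal D$ inside the faces and a function $g$ on the edges. By \eqref{sys}, both vanish in the interior of $Q_3$. For $v=w_\lambda$ we have $p=Dw_0\circ\Phi_\lambda$. A change of variables then shows that $\cN(\lambda,w_\lambda)$ is determined by $J\,\mathcal D\circ\Phi_\lambda$ and $g\circ\Phi_\lambda$. Since $\Phi_\lambda$ is the identity outside $Q_2$, we conclude that
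\begin{equation}\label{inv}
\cN(\lambda,w_\lambda)=\cN(0,w_0).
\end{equation}

\emph{Step 3) Derivatives along the spine.} If $|\lambda|$, $\|v\|$ and $|H|$ are small, then
\[
\|D_v\cN(\lambda,v)-\cL\|\le\frac1{2C_1},\qquad \|\p_\lambda\cN(\lambda,v)\|\le C(\|v\|+|H|).
\]
For small $\eps$, \eqref{below} and \eqref{inv} therefore give
\begin{equation}\label{lip}
\begin{split}
\|w_\lambda-w_0\|&\le2C_1\|\cN(\lambda,w_\lambda)-\cN(\lambda,w_0)\|\\
&=2C_1\|\cN(0,w_0)-\cN(\lambda,w_0)\|\le C\delta|\lambda| .
\end{split}
\end{equation}
So Lemma \ref{induct} applies to $\mathcal G(\lambda,v)=\cN(\lambda,w_0+v)-\cN(0,w_0)$ and $v_\lambda=w_\lambda-w_0$. It shows that $\lambda\mapsto w_\lambda\in\cX$ is analytic near $0$. For $\lambda_0=0$ we have $w_\lambda(x,y)=w(x,y+\lambda')$ on $Q_1$. The bounds on the Taylor coefficients at $\lambda=0$ are exactly \eqref{fact}.

\emph{Step 4) Second derivatives.} By \eqref{lip}, the first derivatives of $w_\lambda$ at $\lambda=0$ have norm at most $C\delta$. So in $Q_1\cap\{r\ge1/4\}$, the derivatives $\p_rw$ and $\p_yw$, taken at fixed $\vartheta$, have $C^{1,\alpha}$ norm at most $C\delta$. In particular the traces $w_l$ have $C^2$ norm at most $C\delta$ there, and so has $Ew$.

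The sheets are smooth in their interiors, so \eqref{wdef} shows that $w$ is $C^2$ inside each face in this region. The only second derivative not yet bounded is $\p_\vartheta^2u_{ij}$. Its coefficient in $\Delta u_{ij}$ is bounded below, and hence $|D^2w|\le C(|\Delta u_{ij}|+\delta)$. On the other hand, \eqref{sys1} and \eqref{lin} give $|\Delta u_{ij}|\le C\delta|D^2w|+C\delta$. For small $\eps$, these two inequalities imply \eqref{second}.
\end{proof}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{schauder}]
Let $K$ be the sum of the three norms of the data, and let $K'=K+\|u\|_{C^1}$. For $Z\in\Gamma_0$, subtract from each $u_{ij}$ its first order Taylor polynomial at $Z$, and call the resulting family $u_Z$. It is compatible, since the compatibility condition can be differentiated along the edges. It solves \eqref{LP} with the data $F-F(Z)$, $f$ and $g-g(Z)$. Lemma \ref{decay} with $\beta=\alpha$ gives
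\[
\|u_Z\|_{Z,\rho}\le CK'\rho^{1+\alpha}
\]
for $\rho\le1$, and for $\rho\ge1$ this bound is trivial. By \eqref{away}, on each face and for $\rho\le20$,
\begin{equation}\label{whit}
\sup_{A_\rho(Z)}|\nabla u-\nabla u(Z)|+\rho^\alpha[\nabla u]_{\alpha;A_\rho(Z)}\le CK'\rho^\alpha .
\end{equation}

We claim that $|\nabla u(X)-\nabla u(X')|\le CK'|X-X'|^\alpha$ for $X=(x,y)$ and $X'=(x',y')$ in the same face. We may assume that $|X-X'|\le1$ and $|x|\le6$. Put $Z=(0,y)$ and $Z'=(0,y')$. If $|X-X'|\le|x|/4$, then both points lie in $A_{2|x|}(Z)$, and \eqref{whit} applies. Otherwise $|x|$ and $|x'|$ are at most $5|X-X'|$. Then \eqref{whit} bounds $|\nabla u(X)-\nabla u(Z)|$ and $|\nabla u(X')-\nabla u(Z')|$ as required. It also bounds $|\nabla u(Z)-\nabla u(Z')|$, because $A_\rho(Z)$ and $A_\rho(Z')$ meet in each face when $\rho=2|Z-Z'|$. This proves the claim.

Thus $\|u\|_{C^{1,\alpha}}\le C(K+\|u\|_{C^1})$. By \eqref{interp} we may replace $\|u\|_{C^1}$ by $\|u\|_{L^2}$. Finally, \eqref{energy} with $\varphi=u$ and Poincar\'e's inequality give $\|u\|_{L^2}\le CK$.
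\end{proof}

\begin{proof}[Proof of Lemma \ref{induct}]
Rescale the norm of $\cY$ so that $C_0=1$. Write the equation as $\cL_0v=R(\lambda,v)$, where
\[
R(\lambda,v)=\sum_{(\gamma,q)\ne(0,0),(0,1)}\lambda^\gamma R_{\gamma,q}(v,\dots,v),\qquad\|R_{\gamma,q}\|\le K^{|\gamma|+q},
\]
and $R_{\gamma,q}$ is $q$-linear. Note that $\|D_vR(\lambda,v)\|=O(|\lambda|+\|v\|)$.

We first show by induction that for each $N\ge0$ there is a polynomial $p_N$ of degree at most $N$ such that $v_\lambda=p_N(\lambda)+O(|\lambda|^{N+1})$. For $N=0$ take $p_0=0$. If the claim holds for $N$, then
\[
\cL_0(v_\lambda-p_N(\lambda))=R(\lambda,p_N(\lambda))-\cL_0p_N(\lambda)+O(|\lambda|^{N+2})=P(\lambda)+O(|\lambda|^{N+2}),
\]
with a polynomial $P$ of degree at most $N+1$. The left side is $O(|\lambda|^{N+1})$, so $P$ is homogeneous of degree $N+1$. Hence
\[
P(\lambda)=\lim_{t\to0}t^{-N-1}\cL_0\big(v_{t\lambda}-p_N(t\lambda)\big).
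\]
The range of $\cL_0$ is closed, so it contains the values of $P$, and therefore its coefficients. We can take $p_{N+1}=p_N+\cL_0^{-1}P$.

This produces a formal series $\sum_{|\gamma|\ge1}v^{(\gamma)}\lambda^\gamma$ which solves the equation. Here $\cL_0v^{(\gamma)}$ is the coefficient of $\lambda^\gamma$ in $R$, and it involves only coefficients of order less than $|\gamma|$. Compare with the scalar equation
\[
z=\sum_{(\gamma,q)\ne(0,0),(0,1)}K^{|\gamma|+q}\lambda^\gamma z^q .
\]
By the implicit function theorem it has an analytic solution $z=\sum_{|\gamma|\ge1}z_\gamma\lambda^\gamma$. The $z_\gamma$ obey the same recursion, with each $R_{\gamma,q}$ replaced by the bound for its norm. By induction $\|v^{(\gamma)}\|\le z_\gamma$. So the formal series converges near $0$ to a solution $\tilde v_\lambda=O(|\lambda|)$. Finally,
\[
\|v_\lambda-\tilde v_\lambda\|\le\|R(\lambda,v_\lambda)-R(\lambda,\tilde v_\lambda)\|\le O(|\lambda|)\,\|v_\lambda-\tilde v_\lambda\| ,
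\]
so $v_\lambda=\tilde v_\lambda$ for small $\lambda$.
\end{proof}

\section{Optimal regularity of the sheets and triple junctions}\label{s4}

Let $w$ be the field of Proposition \ref{param}, let $u$ be the family of its normal components, and put
\[
\kappa(\rho)=\|w^\rho\|_{C^{1,\alpha}(Q_1)},\qquad0<\rho\le4 .
\]
Since $w$ and $Dw$ vanish at $0$, we have $\kappa(\rho)\le C\rho^\alpha$. Theorem \ref{th2} is a consequence of the following improvement.

\begin{proposition}\label{rate}
We have $\kappa(\rho)\le C\rho^{\alpha_*}$, where $C$ depends only on $n$ and $\alpha$.
\end{proposition}

Let us first deduce the theorem. By \eqref{second} for $w^\rho$ and by Proposition \ref{rate},
\[
|D^2w^\rho|\le C(\kappa(4\rho)+\rho)\le C\rho^{\alpha_*}\qquad\text{at points with }r=1/2,\ y=0 .
\]
Hence $|D^2w(x,0)|\le C|x|^{\alpha_*-1}$ for $0<r\le1/2$.

Let $X\in M\setminus M_0$ be close to $P$, and let $Z$ be a nearest point of $M_0$. Apply Proposition \ref{param} at $Z$. In these coordinates $M_0$ is tangent to $\Gamma_0$ at $Z=0$, so $X$ is orthogonal to $\Gamma_0$. Thus $X=(x+w(x,0),0)$, with $|x|$ comparable to $\dist(X,M_0)$. This proves \eqref{curv}, with a constant which depends on $\rho_0$ but not on $Z$.

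By \eqref{curv}, the function $N_{ij}\circ\Psi$ has gradient $O(|x|^{\alpha_*-1})$ near $0$ in the convex set $S_{ij}$. Given two points $X,X'$ of this set, let $e=|X-X'|(b_k+b_l)$. Integrate the gradient along the polygon with vertices $X$, $X+e$, $X'+e$, $X'$. This gives the bound $C|X-X'|^{\alpha_*}$ for the difference of the values, so $N_{ij}\in C^{\alpha_*}(M_{ij})$. The tangent space of $M_l$ is the orthogonal complement of $N_{ij}$ and $N_{jk}$, so it is $C^{\alpha_*}$ too. Theorem \ref{th2} follows.

For the proposition, we rewrite \eqref{sys} in the form \eqref{LP}, with
\begin{equation}\label{data}
\begin{gathered}
F_{ij}=\nabla u_{ij}-a_{ij}(Dw),\qquad f_{ij}=H_{ij}c_{ij}(Dw),\\
g=\sum_{\rm cyclic}\big(N_{ij}(Dw)-\nu_{ij}+\nabla u_{ij}\big).
\end{gathered}
\end{equation}
By \eqref{lin}, $F$ and $g$ are analytic functions of $Dw$ which vanish to second order at $Dw=0$. We need one more lemma, whose proof is given last.

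\begin{lemma}\label{step}
For $0<\rho\le1/4$,
\[
\kappa(\rho)\le\tfrac14\kappa(2\rho)+C\big(\rho^{-1}\|u\|_{4\rho}+\kappa(2\rho)^2+\rho\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{rate}]
Suppose that $\kappa(\rho)\le C\rho^\beta$ for some $\beta\in[\alpha,\alpha_*)$. Since $\frac32\alpha_*<1$, we can choose $\tilde\beta\in[\frac32\beta,2\beta]$ with $\tilde\beta<1$ and $\tilde\beta\ne\alpha_*$. Put $\beta'=\min\{\tilde\beta,\alpha_*\}$.

We have $|Dw|\le C|X|^\beta$ in $B_1$, so the data \eqref{data} satisfy $|F|+|g|\le C|X|^{\tilde\beta}$ and $|f|\le C$. Lemma \ref{decay} gives $\|u\|_\rho\le C\rho^{1+\beta'}$. By Lemma \ref{step}, and since $2^{\beta'}\le2$,
\[
\frac{\kappa(\rho)}{\rho^{\beta'}}\le\frac12\,\frac{\kappa(2\rho)}{(2\rho)^{\beta'}}+C,\qquad0<\rho\le1/4 .
\]
Iteration gives $\kappa(\rho)\le C\rho^{\beta'}$. Starting from $\beta=\alpha$, each repetition of this argument either multiplies the exponent by at least $3/2$ or reaches $\alpha_*$. So $\alpha_*$ is reached after finitely many steps.
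\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
The normal components $u^\rho$ of $w^\rho$ solve \eqref{LP} in $Q_2$, with data satisfying
\[
\|F\|_{C^\alpha}+\|g\|_{C^\alpha}\le C\kappa(2\rho)^2,\qquad|f|\le C\rho .
\]
Let $\eta=\eta_1$ be the cutoff from Section \ref{s3}. Then $\eta u^\rho$ solves \eqref{LP} on $\T$ with the data
\[
\eta F,\qquad \eta f-F\cdot\nabla\eta+2\nabla\eta\cdot\nabla u^\rho+u^\rho\Delta\eta,\qquad
\eta g+\sum_{\rm cyclic}u^\rho_{ij}\nabla\eta .
\]
By \eqref{wu} and Lemma \ref{schauder},
\[
\kappa(\rho)\le C\big(\|u^\rho\|_{C^1(Q_2)}+\kappa(2\rho)^2+\rho\big).
\]
Since $Q_2\subset B_4$, \eqref{interp} gives $\|u^\rho\|_{C^1(Q_2)}\le C\theta\kappa(2\rho)+C_\theta\rho^{-1}\|u\|_{4\rho}$. Choose $\theta$ small.
\end{proof}

\section{A minimizing film with unbounded curvature}\label{s5}

The film constructed here is symmetric about the planes $x_1=0$ and $x_2=0$. Two of its sheets lie in these planes. The other four are mirror images of one minimal surface in a right-angled wedge, of the kind studied in \cite{Br}.

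\begin{proof}[Proof of Theorem \ref{th3}]
We treat $n=2$ first.

\emph{Step 1) The curved sheet.} Put $\sigma=(\pi-\omega)/2$ and $\mu=1/\alpha_*$. Then
\[
\sqrt2\pm i=\sqrt3e^{\pm i\sigma},\qquad(\mu+1)\sigma=\pi/2,\qquad\mu\sigma=\omega/2 ,
\]
where $i$ now denotes the imaginary unit. For small $z$ in the sector $|\arg z|\le\sigma$, define
\[
X(z)=\re\int_0^z\phi(\zeta)\,\zeta^{\mu-1}\,d\zeta,\qquad
\phi(z)=\begin{pmatrix}(\sqrt2-i)+2z+(\sqrt2+i)z^2\\ (\sqrt2+i)+2z+(\sqrt2-i)z^2\\ i(\sqrt2+4z+\sqrt2z^2)\end{pmatrix}.
\]
One checks that $\phi_1^2+\phi_2^2=2(1+2\sqrt2z+z^2)^2=-\phi_3^2$. So $X$ is a conformal minimal immersion away from $z=0$. Write $z=p+iq$ and $D=\sqrt2(1+|z|^2)+2p$. Direct substitution shows that
\begin{equation}\label{normal}
N(z)=\Big(\frac12+\frac{p+\sqrt2q}{D},\ \ -\frac12-\frac{p-\sqrt2q}{D},\ \ \frac{1-|z|^2}{D}\Big)
\end{equation}
satisfies $|N|=1$ and $N\cdot\phi=0$. Thus $N$ is the upward unit normal. The sector is the set where $p\ge\sqrt2|q|$, so
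\begin{equation}\label{lens}
N_1\ge\tfrac12,\qquad N_2\le-\tfrac12 .
\end{equation}
Equality holds in the first inequality when $\arg z=-\sigma$, and in the second when $\arg z=\sigma$.

On the ray $z=te^{-i\sigma}$,
\[
\phi_1(z)\,z^{\mu-1}dz=e^{-i(\mu+1)\sigma}(\sqrt3+2t+\sqrt3t^2)\,t^{\mu-1}dt
\]
is purely imaginary, so $X_1=0$ there. In the same way $X_2=0$ on the ray $\arg z=\sigma$.

In the variable $\xi=z^\mu$, which ranges over $|\arg\xi|\le\omega/2$, the map $X$ is $C^{1,\alpha_*}$ up to the vertex. The differential of $(X_1,X_2)$ at $\xi=0$ is
\[
\xi\mapsto\frac{\sqrt3}{\mu}\big(\re(e^{-i\sigma}\xi),\ \re(e^{i\sigma}\xi)\big),
\]
which maps this sector bijectively onto the quadrant $\{x_1,x_2\ge0\}$. By the argument following \eqref{quad}, near the origin the surface is a graph $x_3=h(x_1,x_2)$ over the quadrant. We have $h\in C^{1,\alpha_*}$, and \eqref{normal} gives $h=(x_2-x_1)/\sqrt2+o(|x|)$. Also $N_1=\frac12$ where $x_1=0$, and $N_2=-\frac12$ where $x_2=0$.

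\emph{Step 2) Minimality.} Let $\hat h(x_1,x_2)=h(|x_1|,|x_2|)$. Divide a small ball around the origin into the sets
\[
E_{1,2}=\{x_3>\hat h,\ \pm x_1>0\},\qquad E_{3,4}=\{x_3<\hat h,\ \pm x_2>0\}.
\]
Regard $N$ as a vector field on the wedge $\{x_1,x_2\ge0\}$, independent of $x_3$. It is divergence free by the minimal surface equation. In the wedge put $V=N-\frac12e_1+\frac12e_2$, and extend $V$ to the ball so that it commutes with the two reflections. Since $V_1=0$ on $\{x_1=0\}$ and $V_2=0$ on $\{x_2=0\}$, the extension is continuous and divergence free. Define
\[
W_{1,2}=V\pm\tfrac12e_1,\qquad W_{3,4}=\pm\tfrac12e_2 .
\]
By \eqref{lens}, $V_1\ge0\ge V_2$ in the wedge. So for every choice of signs,
\[
|V\pm\tfrac12e_1\pm\tfrac12e_2|^2\le(|V_1|+\tfrac12)^2+(|V_2|+\tfrac12)^2+V_3^2=|N|^2=1
\]
in the wedge, and by symmetry the bound $1$ holds everywhere. Thus $|W_a-W_b|\le1$ for all $a,b$.

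On the interface between $E_a$ and $E_b$, the vector $W_a-W_b$ is the unit normal pointing into $E_a$. Indeed, $W_1-W_2=e_1$, $W_3-W_4=e_2$, and $W_1-W_3=N$ in the wedge. The other three cases follow by reflection.

Let $(E_a')$ be a partition into sets of finite perimeter which agrees with $(E_a)$ outside a compact subset of the ball. Let $\Sigma_{ab}$ and $\Sigma'_{ab}$ be the interfaces of the two partitions, with normals $\mathbf n$ and $\mathbf n'$ pointing into the set with index $a$. By the divergence theorem, $W_a$ has the same flux through the boundaries of $E_a$ and of $E'_a$ inside the ball. Summing over $a$, we get
\[
\sum_{a<b}\mathcal H^2(\Sigma_{ab})=\sum_{a<b}\int_{\Sigma_{ab}}(W_a-W_b)\cdot\mathbf n
=\sum_{a<b}\int_{\Sigma'_{ab}}(W_a-W_b)\cdot\mathbf n'\le\sum_{a<b}\mathcal H^2(\Sigma'_{ab}).
\]
So the partition is minimizing. Its tangent cone at $0$ is spanned by the four directions $(0,\pm\sqrt2,1)/\sqrt3$ and $(\pm\sqrt2,0,-1)/\sqrt3$, and is congruent to $\T$. By Taylor's theorem, $0$ is a tetrahedral point.

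\emph{Step 3) The curvature.} By \eqref{normal}, $N$ is a smooth function of $z$ whose differential at $0$ is injective. On the other hand, $|dX|$ is comparable to $|z|^{\mu-1}|dz|$, and $|X|$ is comparable to $|z|^\mu$. Hence on the four curved sheets $|\mathrm{II}|$ is comparable to $|z|^{1-\mu}$, that is, to $|X|^{\alpha_*-1}$. Likewise $|N(z)-N(0)|$ is comparable to $|X|^{\alpha_*}$.

The triple curve $X(te^{-i\sigma})$ lies in the plane $x_1=0$. Its unit normal in that plane is $\frac2{\sqrt3}(N-\frac12e_1)$. So its curvature is also comparable to $|X|^{\alpha_*-1}$, and its tangent differs from the tangent at $0$ by an amount comparable to $|X|^{\alpha_*}$. The same argument applies to $X(te^{i\sigma})$ and to the mirror images of the two curves. None of these sheets and curves is $C^{1,\beta}$ at $0$ for $\beta>\alpha_*$.

For $n>2$, take the product of the partition with $\R^m$. The same fields $W_a$ calibrate it, and the curvatures are unchanged.
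\end{proof}

\end{document}
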